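\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Opt}{{\rm Opt}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Sym}{{\rm Sym}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
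\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{proposition}

\title{Optimal points on Hodge generic curves in Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Daw and Ren reduced the Zilber-Pink conjecture to the finiteness of optimal points, and obtained this finiteness for curves under arithmetic conjectures. In this article, we prove a large part of it unconditionally. On any Hodge generic curve in $\Ag$ defined over $\Qb$, where $g\geq3$, all but finitely many optimal points have Hodge group of type $\Sp_{2a}\times\Sp_{2g-2a}$ or $\SL_2^2\times\Sp_{2g-4}$. In particular, the curve contains only finitely many points lying on special subvarieties of less than half the dimension of $\Ag$. The curve may be complete, and the special subvarieties need not be of PEL type. We also give a finiteness theorem for every Shimura variety of abelian type with simple adjoint group.
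\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a connected component of a Shimura variety. For a subvariety $W$ of $S$, write $\langle W\rangle$ for the smallest special subvariety containing it, and $\delta(W):=\dim\langle W\rangle-\dim W$ for its {\bf defect}. A subvariety $W$ of $V\subseteq S$ is {\bf optimal} in $V$ if every strictly larger subvariety of $V$ has strictly larger defect. The Zilber-Pink conjecture asserts that $V$ has finitely many optimal subvarieties. It contains the following statement.

\begin{conjecture}[cf. \cite{DR}, Conjecture 8.2]\label{conj}
For every subvariety $V$ of $S$, the set $\Opt_0(V)$ of optimal points of $V$ is finite.
\end{conjecture}

The main theorem of Daw and Ren (\cite{DR}, Theorem 8.3), combined with the Ax-Schanuel theorem of Mok, Pila, and Tsimerman \cite{MPT}, shows that Conjecture \ref{conj} implies the whole of the Zilber-Pink conjecture. Daw and Ren also deduced Conjecture \ref{conj} for curves from conjectures on Galois orbits and heights (\cite{DR}, Theorem 14.2). The aim of this article is to prove such finiteness without arithmetic hypotheses. Note that the optimal points of a Hodge generic curve are its points of defect at most $\dim S-2$.

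Unconditional progress in $\Ag$ has relied on the G-function method of Bombieri and Andr\'e \cite{Bom,And89}. Daw and Orr \cite{DO} and Papas \cite{Pap22} applied it to curves with a suitable degeneration, and to points with certain kinds of extra endomorphisms. Following Andr\'e \cite{And95}, Papas \cite{Pap25} also expanded around interior points, obtaining bounds that depend on a number of supersingular places. That dependence was removed for $g=2$ in recent preprints of OpenAI \cite{OA1,OA2}, which establish the Zilber-Pink conjecture for Hodge generic curves in $\mathcal A_2$ over $\Qb$.

Our main result concerns all larger $g$. For these, $\Ag$ has no special divisors, so the optimal points of a Hodge generic curve are simply its points that are not Hodge generic.

\begin{theorem}\label{main}
Let $g\geq3$ and let $V$ be a Hodge generic curve in $\Ag$ defined over $\Qb$. For all but finitely many $P\in\Opt_0(V)$, the Hodge group of $P$ is conjugate in $\Sp_{2g}(\CC)$ to one of the block diagonal subgroups
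\begin{align*}
\Sp_{2a}\times\Sp_{2g-2a}\quad(1\leq a\leq g/2),\qquad \SL_2\times\SL_2\times\Sp_{2g-4}.
\end{align*}
\end{theorem}

\begin{corollary}\label{cor}
Let $V$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(1)] The intersection of $V$ with the union of the special subvarieties of dimension less than $\frac12\dim\Ag$ is finite.
\item[(2)] At all but finitely many points of $V$, the endomorphism algebra is a product of totally real fields and has dimension at most $3$.
\item[(3)] If $g\geq5$ is odd, then all but finitely many of the simple abelian varieties on $V$ are Hodge generic.
\end{enumerate}
\end{corollary}

The method applies to other Shimura varieties, by way of a group theoretic criterion (Definition \ref{rigid}). We record two consequences.

\begin{theorem}\label{general}
Let $S$ be of abelian type, with $\QQ$-simple adjoint group $G$, and let $V$ be a Hodge generic curve in $S$ defined over $\Qb$.
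\begin{enumerate}
\item[(1)] Let $H^{\rm nc}_P$ denote the image of the Mumford-Tate group of $P$ in the product of the non-compact factors of $G_\RR$. Only finitely many $P\in V$ satisfy
\begin{align*}
\dim H_P^{\rm nc}<\dim S-\delta(P).
\end{align*}
\item[(2)] Suppose that $S$ is attached to a rational quadratic space $U$ of signature $(n,2)$, with $n\geq3$. There are only finitely many $P\in V$ at which the Hodge classes in $U$ span a subspace of dimension at least $\frac12\dim U$.
\end{enumerate}
\end{theorem}

We do not obtain Conjecture \ref{conj} in full. Our results are about curves, and the two families in Theorem \ref{main} escape the method, for a reason given in Section \ref{note}.

The strategy is as follows. Given infinitely many optimal points of one type, we take one of them as a centre $P_0$. The height of any other point $P$ is a sum of its local proximities to $P_0$. At a place of proximity, the Hodge tensors of $P$ and $P_0$ can be paired, and the result is invariant under Frobenius. This gives a relation between values of G-functions at $P$ and at a Galois conjugate of $P$. A non-trivial relation bounds the height of $P$ polynomially in its degree, and point counting then gives finiteness.

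This strategy is the one used for abelian surfaces in \cite{OA1}. In particular, the comparison with a Frobenius conjugate, the separate treatment of finitely many correspondences, and the use of an auxiliary level structure all appear there. Three further ingredients are needed here. The first is a height bound that does not depend on the coefficients of the relation (Proposition \ref{gfun}); it allows arbitrary Hodge tensors, with no control of their de Rham denominators. The second is a description of the trivial relations by a group of symmetries, which we confront with weak admissibility (Sections \ref{sym} and \ref{frob}). The third is an $\ell$-adic argument that removes a finite group of symmetries (Lemma \ref{ladic}); it is required for abelian varieties of Weil type, among others. The final count follows \cite{HP} and \cite{DR}, and uses a recent estimate of Baldi, Binyamini, Daw, and Urbanik \cite{BBDU}.

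\paragraph{Conventions}
\begin{itemize}
\item Curves and subvarieties are irreducible, and $\Qb$ is a subfield of $\CC$.
\item On a smooth curve, $h\geq1$ is a logarithmic Weil height for an ample divisor on its completion. On a product of curves, $h$ is the sum of the heights of the coordinates.
\item A {\bf monodromy group} is always the Zariski closure of the image of the fundamental group.
\end{itemize}

\section{Hodge tensors and Galois conjugates}\label{setup}

Let $S$, $G$, and $V$ be as in Theorem \ref{general}, and suppose that $n:=\dim S\geq2$. This includes the situation of Theorem \ref{main}. By \cite{DR}, Remark 2.3, we may assume that $S$ is of Hodge type and has neat level. After a finite cover and an isogeny, we obtain a smooth curve $C$, finite over $V$, and a principally polarized abelian scheme $A\to C$. When $S=\Ag$, we take the universal family.

The Lie algebra of the derived generic Mumford-Tate group defines a subvariation $\g$ of ${\rm End}\,H^1(A)$. Its monodromy group is $G$, by Andr\'e's normality theorem \cite{And92}. A {\bf tensor space} is a finite direct sum $T$ of tensor powers of $\g$, with the pairing $\langle\ ,\ \rangle$ induced by the Killing form. For $P\in C(\Qb)$, the symbols $\g_P$ and $T_P$ refer to the de Rham realizations, which are filtered $\Qb$-vector spaces. We have $\dim F^1\g_P=n$. We fix a number field $K$ over which these data are defined, and we put $D(P):=[K(P):K]$.

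By Deligne's theorem \cite{Del}, the rational Hodge tensors at $P$ have de Rham components in $T_P$, and their conjugates under $\sigma\in\Gal(\Qb/\QQ)$ are the Hodge tensors at the point $P^\sigma$ of the conjugate family $A^\sigma\to C^\sigma$. Moreover, $\Gal(\Qb/K(P))$ acts on the Hodge tensors in $T_P$ through a finite group. Its order is bounded in terms of $\dim T$, by Minkowski's theorem. It also follows that $\g^\sigma$ underlies a rational variation, whose monodromy group $G^\sigma$ is again adjoint and $\QQ$-simple.

\begin{definition}
A {\bf marked point} is a point $P\in C(\Qb)$ together with a connected reductive $\QQ$-subgroup $H\neq G$ containing the image of the Mumford-Tate group of $P$. Its {\bf type} is the $G(\CC)$-conjugacy class of $H_\CC$.
\end{definition}

The tensors fixed by $H$ are Hodge tensors, so $H$ has a de Rham realization acting on $\g_P$, which we denote by the same letter. Recall that the Mumford-Tate groups of the points of $S$ fall into finitely many complex conjugacy classes.

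\begin{definition}
A curve in $C\times C^\sigma$ is {\bf exceptional} if it dominates both factors and the monodromy group of $\g\oplus\g^\sigma$ along it is not $G\times G^\sigma$.
\end{definition}

\begin{lemma}[cf. \cite{OA1}, Section 2]\label{exc}
There are finitely many exceptional curves. On the normalization $\widetilde E$ of such a curve $E$, there is an isomorphism $\Psi:\g^\sigma\to\g$ of Lie algebras and of rational variations of Hodge structure, whose graph gives the monodromy group. Its de Rham realization is defined over $\Qb$.
\end{lemma}

\begin{proof}
By Goursat's lemma, the monodromy group is the graph of an isomorphism defined over $\QQ$. This gives a flat isomorphism $\Psi$ of Lie algebras, which is unique and hence defined over $\Qb$. The graph is its own normalizer. By the normality theorem, it therefore contains the image of the generic Mumford-Tate group of $E$, and so $\Psi$ respects the Hodge structures.

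The image of $E$ in $V\times V^\sigma$ has weakly special defect $n-1$, whereas $V\times V^\sigma$ has weakly special defect $2n-2$. Hence the image is weakly optimal. By \cite{DR}, Proposition 6.3, and \cite{MPT}, its weakly special closure is the image of a fibre of one of finitely many pre-special subvarieties. Since the graph is its own normalizer, that fibre is the whole pre-special subvariety. So the image of $E$ is a component of one of finitely many intersections. Finally, the family has only finitely many conjugates.
\end{proof}

For instance, the diagonal of $C\times C$ is exceptional, with $\Psi=1$.

\section{Proximity and Weil groups}\label{prox}

By a {\bf place} above $p\leq\infty$, we mean an embedding $v:\Qb\to\Qb_p$, where $\Qb_\infty:=\CC$. The places above each $p$ carry an invariant probability measure, and the product formula reads $\int\log|\alpha|_v\,dv=0$. All of the conditions that we impose on $v$ depend only on its restriction to some number field.

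Let $o$ be a point on a smooth curve over $\Qb$ and let $x$ be a rational function with a simple zero at $o$. There are radii $0<r_p\leq1$, equal to $1$ for almost all $p$, such that the local inverse of $x$ identifies $\{|x|_v<r_p\}$ with a {\bf disc} around $o$, for every $v$. For $P\neq o$, put
\begin{align*}
\lambda_v(P):=\log(r_p/|x(P)|_v)
\end{align*}
if $P$ lies in this disc, and $\lambda_v(P):=0$ otherwise. On a product of two pointed curves, $\lambda_v$ is the minimum of the two functions. We call $v$ a {\bf near} place for $P$ if $\lambda_v(P)>0$. The {\bf mass} of a set $\Sigma$ of places is $\int_\Sigma\lambda_v(P)\,dv$.

On a curve, $\lambda$ is a local height for the divisor $o$. Hence the total mass is $\ll h(P)$, and it is $\gg h(P)$ once $h(P)$ is large. Shrinking finitely many radii changes masses by $O(1)$. We do so freely, using conjugate discs on conjugate curves.

The flat sections of a Gauss-Manin connection converge on suitably chosen discs (see \cite{Ogus} for the primes of good reduction). For a vector $t$ in the fibre at $P$ and a near place $v$, we write $t_v$ for its parallel transport to the fibre at $o$, tensored with $\Qb_p$. The transports at the various places are points of a single torsor under the monodromy group, defined over $\Qb$.

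Let $W_p$ be the Weil group of $\QQ_p$ for $p<\infty$, and let $W_\infty:=\Gal(\CC/\RR)$. Given $v$, the group $W_p$ acts on $\Qb$. We define a semilinear action $\phi$ of $W_p$, and a nilpotent operator $N$, on $H^1_{\rm dR}(A_P)\otimes_v\Qb_p$. If $p=\infty$, the action is complex conjugation with respect to the Betti real structure, and $N=0$. If $p<\infty$, the space equals $D_{\rm pst}\otimes_{\QQ_p^{\rm nr}}\Qb_p$, where $(D_{\rm pst},\varphi,N)$ is Fontaine's module of $H^1(A_P,\QQ_p)$ and we take $\log p=0$. We put $\phi_w:=\varphi^j\otimes w$ when $w$ induces the $p^j$-th power on the residue field.

These operators act on ${\rm End}\,H^1$ and its tensor powers. We need two known facts.
\begin{enumerate}
\item[(W1)] Rational Hodge tensors are fixed by $\phi_w$ and killed by $N$. In particular, $\phi_w$ and $N$ act on $\g_P$, compatibly with the bracket.
\item[(W2)] If the discs around $P_0\in C(\Qb)$ are suitably shrunk, parallel transport commutes with $\phi_w$ and $N$.
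\end{enumerate}
The first is due to Deligne \cite{Del} for $p=\infty$, and to Blasius and Wintenberger \cite{Bla} otherwise. The second is clear for $p=\infty$. For almost all $p$, it holds on the whole residue disc, by the comparison with the crystalline cohomology of the common reduction \cite{BO,Ogus}. For the remaining $p$, it follows from Shimizu's theorem that a de Rham local system is horizontal semistable near any classical point, after a finite extension of the base field (\cite{Shi}, Theorem 9.2 and its proof).

At the centre $P_0$, we linearize the action. Define an isomorphism of Lie algebras
\begin{align*}
\Phi_w:\g^w_{P_0^w}\otimes_v\Qb_p\to\g_{P_0}\otimes_v\Qb_p,\qquad \Phi_w(u^w)=\phi_w(u).
\end{align*}

\begin{lemma}\label{wa}
Let $Y$ be a subspace of $F^1\g_{P_0}\otimes_v\Qb_p$ that is stable under every $\phi_w$ and killed by $N$. Suppose that $\Phi_w$ fixes $Y$ pointwise for all $w$ in an open subgroup of finite index. Then $Y=0$.
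\end{lemma}

\begin{proof}
For $p=\infty$, we have $Y\subseteq F^1\cap\overline{F^1}=0$. Let $p<\infty$. Stability under inertia shows that $Y$ descends to $\QQ_p^{\rm nr}$, and the descended space is stable under $\varphi$ and $N$. Over a sufficiently large finite extension of $\QQ_p$, it is therefore a subobject of a weakly admissible filtered $(\varphi,N)$-module. A positive power of $\varphi$ is the identity on it, so its Newton number is $0$. Its Hodge number is at least $\dim Y$, and cannot exceed the Newton number.
\end{proof}

\section{A height bound for linear relations}

Let $B$ be a product of $d\in\{1,2\}$ smooth curves over $\Qb$, with base point $o$. Let $\cE$ be a direct sum of pullbacks, from the factors, of direct summands of Gauss-Manin connections. Assume that its monodromy group $M\subseteq\GL(\cE_o)$ is connected. The connection is regular and semisimple, so the flat subbundles of its tensor constructions correspond to the $M$-stable subspaces of their fibres at $o$.

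\begin{proposition}\label{gfun}
There is a constant $c$ with the following property. Let $Q\in B(\Qb)$ differ from $o$ in each coordinate. If $d=2$, assume that $\cE$ has monodromy group $M$ along every curve through $Q$ that dominates both factors. Let $t\in\cE_Q$, let $f$ be a linear form on $\cE_o$, both defined over $\Qb$, and let $0<\rho\leq1/2$.

Let $\Sigma$ be the set of near places at which $f$ vanishes at $t_v$, but not on the whole orbit $Mt_v$. If $\Sigma$ has mass at least $\rho h(Q)$, then $h(Q)\leq\rho^{-c}$.
\end{proposition}

\begin{proof}
We may assume that $\rho h(Q)$ exceeds any given constant. This allows us to shrink the discs and to delete finitely many points from each factor. So we assume that $B$ is affine, that the parameters $x=(x_1,\ldots,x_d)$ are \'etale, and that $\cE$ is a trivial bundle. We also assume that $2r_\infty\leq1$ and that the expansions at $o$ converge for $|x_i|<2r_\infty$. Degrees and heights of functions refer to polynomial expressions in fixed affine coordinates.

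Gauss-Manin connections are G-connections (\cite{And89}, Chapters IV and V). This has two consequences. First, the Taylor coefficients of order at most $j$ of a fundamental matrix at $o$ have joint height $\ll j$. Second, the matrices of the operators $\nabla^{[\beta]}:=\nabla^\beta/\beta!$ with $|\beta|\leq j$ have entries of degree $\ll|\beta|$ and joint height $\ll j$. On $\cP_L:=\Sym^L\cE^\vee$, the same holds by the Leibniz rule, with heights $\ll Lj$.

Below, an integer $m$ tends to infinity while $Q$, $t$, $f$, and $\rho$ stay fixed. The constants in $\ll$ are independent of these data, but those in $o(m)$ need not be. This is why the heights of $t$ and $f$ disappear.

\medskip
{\it The auxiliary section.} Let $\cI_L$ be the largest flat subbundle of $\cP_L$ whose fibre at $Q$ vanishes at $t$. For every near place, $\cI_{L,o}$ is the space of forms of degree $L$ vanishing on $Mt_v$. Let $q_L$ be the rank of $\cP_L/\cI_L$. The orbit is irreducible and $f$ does not vanish on it. Hence
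\begin{align*}
\cI_{L,o}+f\cP_{L-1,o}
\end{align*}
has codimension $q_L-q_{L-1}$ in $\cP_{L,o}$.

Put $\kappa:=\lceil c_1/\rho\rceil$, where $c_1$ is a large constant, and $\epsilon:=\kappa^{-d}/2$. Since $q_L\leq(L+1)^{{\rm rk}\,\cE}$, there exists $1\leq L\ll\epsilon^{-2}$ such that $q_L-q_{L-1}\leq\epsilon q_L$. Fix this $L$ and put $q:=q_L$. Thus $\kappa$, $L$, and $q$ are bounded by fixed powers of $\rho^{-1}$.

Let $\cQ$ be a flat complement to $\cI_L$ and choose $q$ generically independent regular sections of $\cQ$. Let $F$ be a linear combination of them, whose coefficients are polynomials of degree less than $m$ in each $x_i$. In a flat frame at $o$, write $F=\sum_\alpha F_\alpha x^\alpha$, with $F_\alpha\in\cP_{L,o}$. Put $k:=\kappa m$ and require that
\begin{align*}
F_\alpha\in\cI_{L,o}+f\cP_{L-1,o}\quad\text{for }|\alpha|<k.
\end{align*}
These are at most $qm^d/2$ linear equations in $qm^d$ unknowns, over a number field independent of $m$. For large $m$, they have height $\ll Lk$. Siegel's lemma gives a non-zero solution of height $\ll Lk$. We scale it so that one coefficient is $1$, and write $|F|_v$ for the largest absolute value of a coefficient.

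The flat endomorphisms of $\cP_L$ form a finite dimensional space. So, for large $m$, the image of $F$ under any of them has coordinates of degree $\ll m$. Hence there is a constant integer $c_2\geq1$, independent of $c_1$, such that
\begin{align}\label{order}
\text{no non-zero such image vanishes to order greater than $c_2m$ along a divisor.}
\end{align}
Put $J:=c_2m+q$.

\medskip
{\it Vanishing at $Q$.} Let $|\beta|\leq J+m$ and let $y\in\Qb$ be the value at $t$ of the form $(\nabla^{[\beta]}F)(Q)$. The bounds recalled above give
\begin{align*}
\int\log^+|y|_v\,dv\ll mh(Q)+Lk.
\end{align*}
Now let $v\in\Sigma$ and write $\lambda_v:=\lambda_v(Q)$. Then $y$ is the $\beta$-th Taylor coefficient at $Q$ of the function $\sum_\alpha F_\alpha(t_v)x^\alpha$, which vanishes to order $k$ at the origin. Suppose that $p<\infty$. On the polydisc of radius $r_pe^{-\lambda_v/2}$, this function is bounded by $e^{o(m)}|F|_v$. The Schwarz lemma gains a factor $e^{-k\lambda_v/2}$ on the polydisc of radius $r_pe^{-\lambda_v}$, and Cauchy's inequality gives
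\begin{align*}
\log|y|_v\leq-k\lambda_v/2+|\beta|(\lambda_v-\log r_p)+\log|F|_v+o(m).
\end{align*}
For $p=\infty$, we obtain the same inequality by doubling both radii. If $y\neq0$, the product formula yields
\begin{align*}
\rho kh(Q)\ll mh(Q)+Lk.
\end{align*}
When $c_1$ is large enough, this implies $h(Q)\ll L/\rho$, and we are done. So we may assume that all of the numbers $y$ vanish.

\medskip
{\it The zero estimate.} Let $\cF\subseteq\cQ$ be the smallest flat subbundle containing $F$, and let $s$ be its rank. Call a {\bf minor} any coordinate of a section
\begin{align*}
\nabla^{[\beta_1]}F\wedge\cdots\wedge\nabla^{[\beta_s]}F,\qquad|\beta_i|\leq J.
\end{align*}
The minors have degree $\ll qm$ and joint height $\ll qLk$. The derivatives of $F$ of order at most $q$ generically span $\cF$, so there is a non-zero minor $\Delta$ with all $|\beta_i|\leq q$.

Evaluation at $t$ is non-zero on $\cF_Q$, because $\cF\not\subseteq\cI_L$. Complete it to a formal flat basis of $\cF^\vee$ at $Q$. In this basis, the first coordinate of each $\nabla^{[\beta_i]}F$ vanishes to order at least $m$. Therefore every minor vanishes to order at least $m$ at $Q$. If $d=1$, the arithmetic B\'ezout inequality \cite{Phi}, applied to $\Delta$, gives $mh(Q)\ll qLk$, as required.

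Let $d=2$ and let $B'$ be a curve through $Q$ dominating both factors. Let $\cF_j$ be the span, over the function field of $B'$, of the restrictions of the $\nabla^\beta F$ with $|\beta|\leq j$. For some $j$ with $c_2m\leq j\leq J$, we have $\cF_j=\cF_{j+1}$. Then $\cF_j$ is flat along $B'$. By our assumption on monodromy, it is the restriction of a flat subbundle $\cF'$ of $\cF$. Apply to $F$ a flat projector with kernel $\cF'$. The image vanishes along $B'$ to order greater than $c_2m$, so it is zero by (\ref{order}). Hence $\cF'=\cF$, and some minor is non-zero on $B'$.

Suppose that all minors vanish on a fibre through $Q=(Q_1,Q_2)$, say the one above $Q_1$. Differentiating the wedge product that defines $\Delta$, we see that $\Delta$ vanishes along this fibre to order at least $J-q\geq m$. Specialize the second coordinate to a point of height $o(m)$ at which $\Delta$ remains non-zero. As in the case $d=1$, we get $h(Q_1)\ll qL\kappa$. This suffices, because $\rho h(Q)$ is at most the mass of $\Sigma$, which is $\ll h(Q_1)$.

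Otherwise, no curve through $Q$ lies in the common zero locus of the minors. Let $Z$ be the part of the divisor of $\Delta$ whose components pass through $Q$. It has degree $\ll qm$ and height $\ll qLk$. Some linear combination of $\ll qm$ minors, with integer coefficients $\ll qm$, meets $Z$ properly. The intersection multiplicity at $Q$ is at least $m^2$, so the arithmetic B\'ezout inequality gives
\begin{align*}
m^2h(Q)\ll qm\cdot qLk.
\end{align*}
Thus $h(Q)\ll q^2L\kappa$, which completes the proof.
\end{proof}

\section{Symmetries of a pair of subgroups}\label{sym}

In this section, we work over $\CC$. The conditions that we consider are constructible. So, when the data are defined over $\Qb$, a statement for general $\gamma\in G$ holds on a dense open subset defined over $\Qb$, and for its points in any $\Qb_p$.

\begin{definition}
Let $H$ and $H'$ be conjugate connected reductive subgroups of $G$. We denote by $\Theta(H,H')$ the group of automorphisms $a$ of $G$ such that $f\circ a=f$ for every regular function $f$ on $G$ that is left invariant under $H$ and right invariant under $H'$. We put $\Theta_\gamma(H):=\Theta(H,\gamma H\gamma^{-1})$.
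\end{definition}

We identify automorphisms of $G$ with those of its Lie algebra $\g$. Note that $\Theta_\gamma(H)\subseteq\Theta_\gamma(H_1)$ whenever $H\subseteq H_1$. The functions in the definition are spanned by the matrix coefficients $\gamma\mapsto\langle s,\gamma t\rangle$, where $s$ and $t$ are tensors fixed by $H$ and $H'$, respectively.

\begin{lemma}\label{theta}
\begin{enumerate}
\item[(1)] Let $a\in\Theta(H,H')$ be inner and let $R$ be an irreducible representation of $G$. Then $a$ acts on $R^H$ and $R^{H'}$ by one and the same scalar. In particular, $a$ normalizes $H$.
\item[(2)] For general $\gamma$, the group $\Theta_\gamma(H)$ fixes $\h^\perp\cap\gamma\h^\perp$ pointwise.
\item[(3)] For general $\xi\in\h^\perp$, the group $\Theta_{\exp\xi}(H)$ fixes $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $s\in(R^\vee)^H$ and $t\in R^{H'}$. The pairs $(s,t)$ and $(a^{-1}s,a^{-1}t)$ define the same matrix coefficient, so $a^{-1}s\otimes a^{-1}t=s\otimes t$. Since $(R^\vee)^H$ is dual to $R^H$, the claim follows by applying this to $R$ and to $R^\vee$. The group $H$ is the pointwise stabilizer of the spaces $R^H$, so it is normalized by $a$.

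(2) The general double coset $H\gamma H$ is closed, by a theorem of Luna \cite{Lun}. Hence, at a general point, the differentials of the invariant functions span the conormal space of the double coset. After right translation by $\gamma^{-1}$, this space is $(\h+\gamma\h)^\perp$, and the differentials are fixed by $\Theta_\gamma(H)$.

(3) The set $H\exp(\h^\perp)$ contains a neighbourhood of $1$, so (2) applies to $\gamma=\exp\xi$ for $\xi$ outside a proper analytic subset. Clearly $\xi\in\h^\perp\cap\gamma\h^\perp$.
\end{proof}

For the same reason, a condition on $\gamma$ that is invariant under $H$ holds generically as soon as it holds for $\gamma=\exp\xi$, with $\xi$ general in $\h^\perp$.

\begin{definition}\label{rigid}
A marked point $(P,H)$ is {\bf rigid} if, for general $\gamma$, the group $\Theta_\gamma(H)$ fixes a non-zero vector of $F^1\g_P$.
\end{definition}

\begin{lemma}\label{rigidgen}
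The points in either part of Theorem \ref{general}, marked by their Mumford-Tate groups, are rigid.
\end{lemma}

\begin{proof}
In part (1), the space $F^1\g_P\cap\h^\perp$ has dimension $n-\delta(P)$ and lies in the non-compact factors. Orthogonality to $\gamma\h$ imposes at most $\dim H_P^{\rm nc}$ conditions on it, and we apply Lemma \ref{theta} (2).

In part (2), let $L$ be the span of the Hodge classes. For general $\gamma$, the spaces $L$ and $L':=\gamma L$ span $U_\CC$ and are not orthogonal. Let $a\in\Theta_\gamma(H)$. It preserves the squares of the matrix coefficients of $U_\CC$ attached to $s\in L$ and $t\in L'$. In particular, it fixes the class of the traceless symmetric square of $U_\CC$. This excludes triality, so $a$ comes from an isometry of $U_\CC$. As above, $as\otimes at=\pm s\otimes t$. Hence $a$ acts by signs on $L$ and $L'$, and the signs agree. So $\Theta_\gamma(H)$ is trivial.
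\end{proof}

For the rest of this section, let $S=\Ag$, with $g\geq3$. We say that $P$ is {\bf unitary} if $A_P$ has a non-zero endomorphism $t$ that is skew for the Rosati involution and satisfies $t^2\in\QQ$. Such a $t$ is an invertible Hodge class in $\g$. Its centralizer in $G$ is a form of $\GL_g/\{\pm1\}$.

\begin{proposition}\label{class}
Let $P\in C(\Qb)$ be neither Hodge generic nor unitary. Suppose that its Hodge group is not conjugate to $\Gm\times\Sp_{2g-2}$, or to one of the groups in Theorem \ref{main}. Then $P$, marked by its Mumford-Tate group, is rigid.
\end{proposition}

\begin{proof}
Let $U:=H^1(A_P,\CC)$ and let $H\subseteq\Sp(U)$ be the Hodge group. Every automorphism of $G$ is inner, and we lift it to $\Sp(U)$. It suffices to find $H_1\supseteq H$, and a non-zero non-degenerate $H_1$-stable subspace $U'$, on which $\Theta_\gamma(H_1)$ acts by scalars for general $\gamma$. Indeed, this group then fixes $\mathfrak{sp}(U')$, which meets $F^1\g_P$ non-trivially.

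We first do this for four kinds of group $H_1$. Let $\xi\in\h_1^\perp$ be general and let $a\in\Theta_{\exp\xi}(H_1)$. By Lemma \ref{theta}, $a$ normalizes $H_1$ and commutes with $\xi$. We write $\xi_{ij}:U_j\to U_i$ for the blocks of $\xi$.

\medskip
(a) Let $U=U_1\perp U_2$, where $U_2$ may be zero, and let $H_1=H'\times\Sp(U_2)$, with $H'$ a proper irreducible subgroup of $\Sp(U_1)$. Then $a$ preserves $U_1$. The normalizer of $H'$ lies in a maximal closed subgroup $M$ of $\Sp(U_1)$ with irreducible identity component. By \cite{BGS}, Theorem 5, two general conjugates of such a group meet in the centre. The restriction of $a$ lies in $M$ and commutes with $\exp\xi_{11}$, where $\xi_{11}$ is general in $\h'^\perp$. So it is central.

(b) Let $U=(U_+\oplus U_-)\perp U_2$, where $U_\pm$ are isotropic of dimension at least $2$ and $U_2\neq0$, and let $H_1=\GL(U_+)\times\Sp(U_2)$. If $a$ exchanged $U_+$ and $U_-$, it would conjugate $\xi_{2+}\xi_{+-}\xi_{-2}$ to $\xi_{2-}\xi_{-+}\xi_{+2}$. This is impossible, as the traces of their squares are non-zero and can be scaled independently. So $a$ preserves $U_+$. There it commutes with $\xi_{+-}\xi_{-+}$, which has distinct eigenvalues, and with $\xi_{+2}\xi_{2+}$, which has no zero entry in the resulting eigenbasis. Hence $a$ is a scalar on $U_+$. As it commutes with $\xi_{-+}$, it is a scalar on $U_+\oplus U_-$.

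In the next two cases, $U$ is an orthogonal sum of at least three non-zero spaces $U_i$, which $a$ permutes. By Lemma \ref{theta} (1), $a$ acts by a scalar on the traceless combinations of the projectors. Therefore $a$ preserves each $U_i$.

(c) Let $H_1=\Sp(U_1)\times\Sp(U_2)\times\Sp(U_3)$, with $\dim U_3\geq\dim U_2\geq4$. The eigenspaces of $\xi_{23}\xi_{32}$ split $U_2$ into at least two planes, all preserved by $a$. Also, $a$ commutes with $y:=\xi_{23}\xi_{31}\xi_{12}$. For fixed $\xi_{23}$, this is a general endomorphism of $U_2$ factoring through $U_1$. So its blocks $y_{ij}$ with respect to the planes are invertible, and $y_{11}$ and $y_{12}y_{21}$ generate the endomorphism algebra of the first plane. Hence $a$ is a scalar on $U_2$.

(d) Let $\dim U_1=2$, and let $H_1$ be $\Gm\times\Sp(U_2)\times\Sp(U_3)$ or $\prod_{i=1}^4\Sp(U_i)$. On $U_1$, the element $a$ commutes with the general endomorphism $\xi_{12}\xi_{23}\xi_{31}$. It also commutes with $\xi_{11}$ in the first case, and with $\xi_{12}\xi_{24}\xi_{41}$ in the second. So it is a scalar on $U_1$.

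\medskip
It remains to see that one of these cases applies. Suppose that $H$ preserves an isotropic subspace of dimension at least $2$. Then (b) applies unless all such subspaces are Lagrangian. In that event, as $g\geq3$, the module $U$ is the sum of two irreducible Lagrangians. The endomorphism algebra of $A_P$ is then an imaginary quadratic field or a quaternion algebra over $\QQ$, possibly split. So $P$ is unitary, contrary to assumption.

Otherwise, $U$ is an orthogonal sum of pairwise non-isomorphic irreducible modules and of at most one plane on which $H$ acts through $\Gm$. Here we use that $U^H=0$. By (a), we may assume that $H$ acts on each irreducible summand through the full symplectic group. By Goursat's lemma, $H$ is then the product of its images. Our hypotheses leave at least three summands. If $\Gm$ occurs, (d) applies after grouping summands. If it does not occur and there are exactly three summands, then at most one is a plane, and (c) applies. With four or more summands, (d) applies if one is a plane, and (c) applies if none is.
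\end{proof}

\begin{lemma}\label{left}
Let $\gamma$ be general.
\begin{enumerate}
\item[(1)] If $H$ is the image of $\GL_g$, then every $a\in\Theta_\gamma(H)$ satisfies $a^2=1$.
\item[(2)] If $H$ is the image of $\Gm\times\Sp_{2g-2}$, then the elements of $\Theta_\gamma(H)$ that fix the centre of $\h$ act by scalars on the plane $U_1$ on which $\Gm$ acts.
\end{enumerate}
In both cases, each element of $\Theta_\gamma(H)$ acts by one and the same sign on the centres of $\h$ and $\gamma\h$.
\end{lemma}

\begin{proof}
The last assertion is Lemma \ref{theta} (1) for $R=\g$, since the Killing form is preserved. Take $\gamma=\exp\xi$ as before. In (1), $\h$ is the fixed algebra of an involution $\iota$ that inverts a maximal torus, and $a$ commutes with $\iota$. The centralizer of $\xi$ is such a torus, and it contains $a$. So $a=a^{-1}$. In (2), the restriction of $a$ to $U_1$ is diagonal and commutes with the invertible antidiagonal block $\xi_{11}$.
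\end{proof}

\section{Frobenius elements as symmetries}\label{frob}

Fix a marked point $(P_0,H_0)$ and take $P_0$ as the centre of our discs on $C$. Here $G$ denotes the de Rham realization of the group at $P_0$. If $(P,H)$ is another marked point and $v$ is a near place, we write $H_v$ for the parallel transport of $H$.

\begin{definition}
Let $\Omega$ be a dense open subset of $G$ defined over $\Qb$. A near place $v$ is {\bf good} for $(P,H)$ if the following hold.
\begin{enumerate}
\item[(G1)] We have $H_v=\gamma H_0\gamma^{-1}$ for some $\gamma\in\Omega(\Qb_p)$.
\item[(G2)] For each $w\in W_p$, the pair $(P,P^w)$ lies on a unique exceptional curve $E$. It has a unique lift to $\widetilde E$, and this lift lies in the disc around a point $\tilde o$ above $(P_0,P_0^w)$.
\item[(G3)] For each $w\in W_p$, the automorphism $a_w:=\Phi_w\circ\Psi_{\tilde o}^{-1}$ belongs to $\Theta(H_0,H_v)$.
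\end{enumerate}
The discs on $\widetilde E$ are taken disjoint, and small enough to map into those on $C\times C^w$.
\end{definition}

\begin{proposition}\label{good}
Given $\Omega$ and $\eta>0$, there is a constant $c$ with the following property. If $(P,H)$ has the same type as $(P_0,H_0)$ and $h(P)>(2D(P))^c$, then the near places that are not good have mass at most $\eta h(P)$.
\end{proposition}

\begin{proof}
Put $\rho:=c'/D(P)$, where $c'>0$ is a small constant. We will apply Proposition \ref{gfun} to finitely many fixed bundles. We take $c$ so large that its conclusion always fails. The sets $\Sigma$ to which we apply it then have mass $\ll\rho h(P)$.

Let $e:=\dim H_0$. In the orbit of the line $\wedge^e\h_0$, the complement of the image of $\Omega$ lies in a proper hypersurface section, of degree $j$, say. Apply Proposition \ref{gfun} on $C$ to $\Sym^j(\wedge^e\g)$, taking for $t$ the $j$-th power of a generator of $\wedge^e\h$. This shows that (G1) holds outside a set of mass $\ll\rho h(P)$.

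Let $T$ be a tensor space, and let $(s_i)$ and $(t_j)$ be bases of the rational tensors in $T$ fixed by $H_0$ and $H$, respectively. We choose $T$, depending only on the type, so that the functions
\begin{align*}
f_{ij}(\gamma):=\langle s_i,\gamma\,t_{j,v}\rangle
\end{align*}
generate the algebra of functions on $G$ invariant under $H_0\times H_v$. As $H_0$ is reductive and proper, some $f_{ij}$ is not constant.

By (W1) and (W2), both $s_i$ and $t_{j,v}$ are fixed by $\phi_w$. Their pairing is therefore fixed by $w$, which means that
\begin{align}\label{rel}
\langle s_i,t_{j,v}\rangle=\langle s_i^w,(t_j^w)_v\rangle\qquad(w\in W_p).
\end{align}
The tuple formed by the fixed data, the point $P$, and the $t_j$ has $\ll D(P)$ conjugates over $\QQ$. For each conjugate, represented by $\sigma$, let $\Sigma_\sigma$ be the set of near places at which some $w\in W_p$ acts on the tuple as $\sigma$. At these places, $\lambda_v(P^\sigma)=\lambda_v(P)$. Furthermore, (\ref{rel}) is a linear relation, independent of $v$, for the transport of $(t_j,t_j^\sigma)\in T\oplus T^\sigma$ from $Q:=(P,P^\sigma)$ to $o:=(P_0,P_0^\sigma)$.

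Suppose that $Q$ lies on no exceptional curve. If $f_{ij}$ is not constant, the relation does not hold on the whole orbit under $G\times G^\sigma$. By Proposition \ref{gfun} with $d=2$, the set $\Sigma_\sigma$ has mass $\ll\rho h(P)$. We discard it.

Suppose that $Q$ lies on an exceptional curve $E$. Since $h(P)$ is large, both $E$ and the lift $\widetilde Q\in\widetilde E$ are unique. By the functoriality of local heights, $\lambda_v(Q)$ is bounded by a constant times the sum of the proximities of $\widetilde Q$ to the points $\tilde o$ above $o$, up to an error with bounded integral. Apply Proposition \ref{gfun} on $\widetilde E$, for each $\tilde o$ and each $(i,j)$. Outside a subset of $\Sigma_\sigma$ of mass $\ll\rho h(P)$, we find that $\widetilde Q$ lies in the disc around some $\tilde o$, and that (\ref{rel}) holds on the whole monodromy orbit. Writing $\Psi$ for $\Psi_{\tilde o}$, this says that
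\begin{align*}
\langle s_i,\gamma\,t_{j,v}\rangle=\langle s_i^w,\Psi^{-1}\gamma\Psi\,(t_j^w)_v\rangle\qquad(\gamma\in G).
\end{align*}
Now $\Phi_w$ is an isometry sending $s_i^w$ to $s_i$ and $(t_j^w)_v$ to $t_{j,v}$. So the right-hand side is $f_{ij}(a_w\gamma a_w^{-1})$, which proves (G3).

The total mass discarded is $\ll D(P)\rho h(P)$. This is at most $\eta h(P)$ if $c'$ is small.
\end{proof}

At a near place, $\Theta(H_0,H_v)$ contains $\exp N$ and is normalized by the $\phi_w$, by (W1) and (W2). The next lemma will be the source of all our contradictions.

\begin{lemma}\label{obs}
Let $v$ be good. Let $\Theta'$ be a subgroup of $\Theta(H_0,H_v)$ that is normalized by the $\phi_w$ and contains $\exp N$ and all of the $a_w$. Then $\Theta'$ fixes no non-zero vector of $F^1\g_{P_0}\otimes_v\Qb_p$.
\end{lemma}

\begin{proof}
Let $Y$ be the space of such fixed vectors and let $u\in Y$. Then $\phi_w(u)$ is also fixed by $\Theta'$, so
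\begin{align*}
\phi_w(u)=a_w^{-1}\phi_w(u)=\Psi_{\tilde o}(u^w).
\end{align*}
This lies in $F^1$, because $\Psi$ respects the Hodge filtrations. Hence $Y$ is stable under $\phi_w$, and it is killed by $N$. If $w$ fixes a field of definition of the family, $P_0$, and $P$, then $E$ is the diagonal and $\Phi_w=a_w$ fixes $Y$ pointwise. We conclude by Lemma \ref{wa}.
\end{proof}

\section{Auxiliary level structures}\label{level}

In this section, $S=\Ag$, with $g\geq3$. Let $\ell$ be a large prime. We may assume that each of the finitely many $\Psi$ identifies the $\ell$-adic lattices, and that the monodromy of $A$ surjects onto $\Sp_{2g}(\ZZ/\ell^m)$ for every $m$ (see \cite{Nor}). These conditions do not involve a centre. Let $\cK$ be the stabilizer of $\mathfrak{sp}_{2g}(\ZZ_\ell)$ in $G(\QQ_\ell)$. Choosing a path from a base point to each $P$, we identify the $\ell$-adic lattice of $\g$ at $P$ with $\mathfrak{sp}_{2g}(\ZZ_\ell)$.

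Given $P_0$ and $m$, shrink the discs so that the \'etale sheaf $\g/\ell^m$ is constant on them. At a near place, we obtain a transport $\tau_v$ from $P$ to $P_0$, which we regard as an element of $\cK$ modulo $\ell^m$.

\begin{lemma}\label{position}
Fix $(P_0,H_0)$, $\Omega$, and $m$. There is a constant $c$ with the following property. Let $(P,H)$ have the same type as $(P_0,H_0)$, with $h(P)>(2D(P))^c$, and let $\gamma\in\Sp_{2g}(\ZZ_\ell)$. Then there is a good place $v$ and, for each $w\in W_p$, there are $b_0,b\in\cK$ such that:
\begin{enumerate}
\item[(1)] $b_0\equiv\gamma b\gamma^{-1}$ modulo $\ell^m$;
\item[(2)] if $t_0$ and $t$ are rational Hodge classes in $\g$ at $P_0$ and $P$, and $a_w$ multiplies both $t_0$ and $t_v$ by a sign $\epsilon$, then $b_0t_0=\epsilon t_0$ and $bt=\epsilon t$;
\item[(3)] if $N=0$, then, for every $j$, we have $a_w^j=1$ if and only if $b_0^j=1$.
\end{enumerate}
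\end{lemma}

\begin{proof}
Consider the connected cover of $C$ that trivializes $\g/\ell^m$. We have $\tau_v=\gamma$ precisely when a certain lift of $P$ lies in the disc around a fixed lift of $P_0$. So these places have mass at least $2\eta h(P)$, for a constant $\eta>0$. By Proposition \ref{good}, one of them is good.

Conjugation by $w$ maps the $\ell$-adic fibres at $P_0$ and $P$ to those at $P_0^w$ and $P^w$. Composing with $\Psi$, taken at $\tilde o$ and at the lift of $(P,P^w)$, we obtain $b_0$ and $b$. Both conjugation and $\Psi$ commute with transport modulo $\ell^m$, which gives (1).

The hypothesis of (2) says that $\Psi t_0^w=\epsilon t_0$ and, after transporting back to $P$, that $\Psi t^w=\epsilon t$. These are identities between Hodge classes, so they hold in every realization.

For (3), note that $\Psi_{\tilde o}$ is induced by a rational similitude respecting the Hodge structures, that is, by a quasi-isogeny $\psi:A_{P_0}\to A_{P_0}^w$. If $p=\infty$, then $a_w$ and $b_0^{-1}$ are induced by the same automorphism of rational Betti cohomology. If $p<\infty$ and $N=0$, then $A_{P_0}$ has potentially good reduction \cite{CI}. In that case, $a_w$ and $b_0^{-1}$ are induced by the crystalline and $\ell$-adic realizations of one quasi-endomorphism $\alpha$ of the reduction, namely a power of the relative Frobenius followed by $\psi^{-1}$. Either condition in (3) is then equivalent to $\alpha^j\in\QQ$.
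\end{proof}

For unitary points, we need a position $\gamma$ that leaves no room for the involutions of Lemma \ref{left}. The difficulty is that the endomorphisms may degenerate modulo arbitrarily high powers of $\ell$.

\begin{lemma}\label{ladic}
Let $(t_i)$ be a sequence in $\mathfrak{sp}_{2g}(\QQ_\ell)$ with $t_i^2\in\QQ_\ell^\times$, and put $I_i:=\{b\in\cK:bt_i=\pm t_i\}$. After passing to a subsequence, there exist $m\geq1$ and $\gamma\in\Sp_{2g}(\ZZ_\ell)$ such that the $I_i$ have a common image $\overline I$ modulo $\ell^m$, and $\overline I\cap\gamma\overline I\gamma^{-1}$ has odd order.
\end{lemma}

\begin{proof}
In this proof, $\g:=\mathfrak{sp}_{2g}(\QQ_\ell)$. Let $\iota_i$ be conjugation by $t_i$ and let $\h_i$ be its fixed algebra. We may assume that $\h_i$ tends to a subalgebra $\h$, and that the image of $I_i$ modulo each power of $\ell$ is eventually constant. Let $I\subseteq\cK$ be the inverse limit of these images. An element congruent to $1$ modulo $\ell$ lies in $I_i$ if and only if its logarithm lies in $\h_i$. The same therefore holds for $I$ and $\h$.

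We first describe $\h$. Let $\omega$ be the symplectic form, and choose $e\in\ZZ_\ell^{2g}$ with $|\omega(e,t_ie)|$ maximal. Then $e$ and $t_ie/\omega(e,t_ie)$ span a unimodular plane, whose rational span is stable under $t_i$. Splitting it off and repeating, we find an integral symplectic basis in which $\iota_i$ inverts the diagonal torus. In terms of root vectors,
\begin{align*}
\h_i=\bigoplus_{\alpha>0}\QQ_\ell\,(e_\alpha+c_\alpha e_{-\alpha}),\qquad|c_{\alpha+\beta}|=|c_\alpha||c_\beta|,
\end{align*}
and we choose the positive roots so that $|c_\alpha|\leq1$. We may assume that the positive system is constant, and that the bases and the $c_\alpha$ converge. There are two cases.

If no $c_\alpha$ tends to $0$, then $\h$ is fixed by a limit involution $\iota$ of the same kind. Its derived algebra is $\mathfrak{sl}_g$, or a special unitary algebra in $g\geq3$ variables. It is thus isotropic, and spanned by nilpotent elements. The only involution in $G$ that centralizes it is $\iota$, which acts as $-1$ on $\g/\h$. If some $c_\alpha$ tends to $0$, then $\h$ is the sum of the nilradical of a proper parabolic subalgebra and the fixed algebra of an involution of its Levi factor. No involution in $G$ centralizes such a nilradical. In both cases, $\h$ is algebraic, and we have the following property.
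\begin{itemize}
\item[$(*)$] An involution of $G$ that normalizes $\h$ and fixes a non-zero vector of $\g/\h$ moves some nilpotent element of $\h$.
\end{itemize}

Next, let $a\in I_i$ be an involution. It commutes with $\iota_i$, and its fixed algebra $\g^a$ is reductive of rank $g$. An involution of a reductive Lie algebra has trace at least minus the rank, so
\begin{align*}
{\rm tr}(\iota_i\,|\,\g^a)\geq-g={\rm tr}(\iota_i\,|\,\g).
\end{align*}
Using a superscript $-$ for the $(-1)$-eigenspace of $a$, we obtain $\dim\h_i^-\leq\dim(\g/\h_i)^-$. Every involution in $I$ is a limit of elements $b_i\in I_i$, and hence of the involutions $b_i(b_i^2)^{-1/2}$. So it satisfies
\begin{align}\label{dim}
\dim\h^-\leq\dim(\g/\h)^-.
\end{align}

Let $\mathbf I$ be the Zariski closure of $I$. Its Lie algebra is $\h$, and the involutions of $I$ lie in finitely many of its conjugacy classes. By (\ref{dim}), the dimension of each class is at most the codimension in $\g/\h$ of the fixed space of a member. Hence a general non-zero $\xi\in\g/\h$ is fixed by only finitely many members $a_1,\ldots,a_r$ of these classes.

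Let $\nu_1,\ldots,\nu_s$ be nilpotent elements of $\h$ whose span contains all of its nilpotent elements, and put $u(z):=\prod_j\exp(z_j\nu_j)\in\mathbf I$. By $(*)$, each $u(z)a_ku(z)^{-1}$ is a non-constant polynomial in $z$. Taking $z$ large on a general line in $\QQ_\ell^s$, we arrange that none of them lies in $\cK$. After replacing $\xi$ by $u(z)\xi$, no involution in $I$ fixes $\xi$.

Lift $\xi$ to $\g$ and put $\gamma:=\exp(\ell^j\xi)$, with $j$ large. If $a\in I\cap\gamma I\gamma^{-1}$, then $a^{-1}\gamma^{-1}a\gamma\in I$. Taking logarithms gives $\xi-a^{-1}\xi=O(\ell^j)$ in $\g/\h$. The involutions in $I$ form a compact set, so, for large $j$, the group $I\cap\gamma I\gamma^{-1}$ contains none. By compactness again, $\overline I\cap\gamma\overline I\gamma^{-1}$ contains no involution when $m$ is large. Here we use that an involution modulo $\ell^m$ is non-trivial modulo $\ell$.
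\end{proof}

\section{Main results (part 1): Height bounds}

\begin{theorem}\label{height}
Let $\Pi$ be an infinite subset of $C(\Qb)$. Assume that one of the following holds.
\begin{enumerate}
\item[(1)] Every point of $\Pi$, marked by its Mumford-Tate group, is rigid.
\item[(2)] $S=\Ag$, with $g\geq3$, and every point of $\Pi$ is unitary.
\item[(3)] $S=\Ag$, with $g\geq3$, and every point of $\Pi$ has Hodge group of type $\Gm\times\Sp_{2g-2}$.
\end{enumerate}
Then there is a constant $c$ such that $h(P)\leq(2D(P))^c$ for infinitely many $P\in\Pi$.
\end{theorem}

\begin{proof}
In each case, we replace $\Pi$ by an infinite subset and choose a centre $P_0\in\Pi$. We then show that no $P\in\Pi$ satisfies $h(P)>(2D(P))^c$, for a suitable $c$.

(1) We may assume that all points have the same type. Take any $P_0\in\Pi$, and let $\Omega$ be the open set given by its rigidity. By Proposition \ref{good}, with $\eta$ small, a point violating the bound has a good place $v$. By (G1), the group $\Theta(H_0,H_v)$ fixes a non-zero vector of $F^1$. This contradicts Lemma \ref{obs}.

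(2) Mark each point by the centralizer of a skew endomorphism $t$ with $t^2\in\QQ^\times$. These marked points all have the same type. Apply Lemma \ref{ladic} to the $\ell$-adic realizations of the $t$, obtaining $\overline I$, $\gamma$, and $m$. Replace $\Pi$ by the resulting subsequence, and only then choose $P_0\in\Pi$. Let $\Omega$ be as in Lemma \ref{left} (1).

If $P$ violates the bound, let $v$ be the place given by Lemma \ref{position}. Every element of $\Theta(H_0,H_v)$ has square $1$, so $N=0$ and $a_w^2=1$ for all $w$. By Lemma \ref{left} and parts (1) and (2) of Lemma \ref{position}, the reduction of $b_0$ lies in $\overline I\cap\gamma\overline I\gamma^{-1}$. By part (3), $b_0^2=1$. As that group has odd order, $b_0\equiv1$ modulo $\ell$, and so $b_0=1$. By part (3) again, $a_w=1$ for all $w$. This contradicts Lemma \ref{obs}, applied to the trivial group.

(3) Mark the points by their Mumford-Tate groups, and let $t$ be a primitive integral generator of the centre of $\h$. Choose $P_0\in\Pi$, with generator $t_0$, and let $\Omega$ be as in Lemma \ref{left} (2). Take $m=1$, and take $\ell$ large and split in the imaginary quadratic field generated by the eigenvalues of $t_0$. Modulo $\ell$, the element $t_0$ has eigenvectors $e_\pm$ with opposite non-zero eigenvalues, and $\omega(e_+,e_-)=1$.

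For $P\in\Pi$, the quadratic form $\omega(e,te)$ modulo $\ell$ is non-zero and has rank at most $2$. Choose a non-zero vector in its radical, and a vector pairing to $1$ with it under $\omega$ on which the form does not vanish. By Witt's theorem, there is a $\gamma$ such that the quadratic form of $\gamma t\gamma^{-1}$ vanishes at $e_+$ but not at $e_-$.

If $P$ violates the bound, apply Lemma \ref{position} with this $\gamma$. Suppose that some $a_w$ negates $t_0$. Then, modulo $\ell$, the similitude $b_0$ negates both $t_0$ and $\gamma t\gamma^{-1}$. So it exchanges the lines of $e_+$ and $e_-$ and preserves the zeros of the quadratic form, which is impossible. Hence every $a_w$ lies in the stabilizer $\Theta'$ of $t_0$ in $\Theta(H_0,H_v)$. This group contains $\exp N$ and is normalized by the $\phi_w$. By Lemma \ref{left} (2), it fixes $\mathfrak{sp}(U_1)$, which meets $F^1$ non-trivially. This contradicts Lemma \ref{obs}.
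\end{proof}

\section{Main results (part 2): Finiteness of optimal points}

We use the following extension of the endomorphism estimates of Masser and W\"ustholz.

\begin{theorem}[\cite{BBDU}, Theorem 4.1]\label{mw}
Fix $g$ and a tensor construction $R$ of weight zero. There are constants $c$ and $c'$ such that, for every principally polarized abelian variety $A'$ of dimension $g$ over a number field $K'\subseteq\CC$, the polarized lattice of integral Hodge tensors in $R(H_1(A'))$ has discriminant at most $c\max\{[K':\QQ],h_F(A')\}^{c'}$. Here $h_F$ is the stable Faltings height.
\end{theorem}

\begin{proposition}[cf. \cite{DR}, Theorem 14.2]\label{count}
For every $c$, there are only finitely many $P\in C(\Qb)$ with $\delta(P)\leq n-2$ and $h(P)\leq(2D(P))^c$.
\end{proposition}

\begin{proof}
By Northcott's theorem, it suffices to bound $D:=D(P)$. The $D$ conjugates of $P$ over $K$ satisfy the same hypotheses. Choose a tensor construction $R$ whose Hodge tensors determine the Mumford-Tate group of every point of $S$, and let $r$ be its dimension. Since $h_F(A_P)\ll h(P)$, Theorem \ref{mw} and Minkowski's theorem show that, at each conjugate, the Hodge tensors in $R$ are spanned by $r$ integral vectors of Hodge norm $(2D)^{O(1)}$.

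Cover $C(\CC)$ by finitely many discs and sectors at the punctures. On each of them, the period map $z$ to the compact dual $X^\vee$ is definable in $\RR_{\rm an,exp}$, by the nilpotent orbit theorem \cite{Sch}. By the norm estimates of \cite{Sch}, the Hodge norm differs from a fixed flat norm by a factor that is polynomial in the logarithm of the distance to the punctures. At a conjugate of $P$, this logarithm is $O(Dh(P))$, by Liouville's inequality. Hence one of our sets, say $\mathcal U$, contains $\gg D$ conjugates, and the corresponding integral vectors have coordinates of size $(2D)^{O(1)}$.

For $\mathbf t\in R_\CC^r$, let $Y_{\mathbf t}\subseteq X^\vee$ be the algebraic set of filtrations for which all entries of $\mathbf t$ lie in $F^0$. Consider the definable set
\begin{align*}
\{(\mathbf t,P')\in R_\RR^r\times\mathcal U:\ z(P')\in Y_{\mathbf t},\ \dim_{z(P')}Y_{\mathbf t}\leq n-2\}.
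\end{align*}
It contains the pairs just constructed, because there the local dimension of $Y_{\mathbf t}$ is $\delta(P)$. Suppose that $D$ is large. By the counting theorem (\cite{HP}, Corollary 7.2; see \cite{DR}, Theorem 9.1), this set contains a continuous path whose first coordinate is semi-algebraic and whose second coordinate is not constant.

The first coordinate lies in a complex algebraic set $B$ of dimension at most $1$. The constructible set
\begin{align*}
\{(\mathbf t,y)\in B\times X^\vee:\ y\in Y_{\mathbf t},\ \dim_yY_{\mathbf t}\leq n-2\}
\end{align*}
has dimension at most $n-1$. So $z$ maps an arc, and hence the whole universal cover of $C(\CC)$, into a proper algebraic subset of $X^\vee$. But the Zariski closure of the image is stable under the monodromy group $G$, which acts transitively on $X^\vee$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
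The points in question have defect at most $n-2$. They are algebraic, being isolated points of the intersection of $V$ with a special subvariety. By Lemma \ref{rigidgen}, they are rigid. If there were infinitely many, Theorem \ref{height} (1) would contradict Proposition \ref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that infinitely many optimal points have Hodge groups outside the stated list. They are algebraic and have defect at most $n-2$. By Proposition \ref{class}, infinitely many of their lifts to $C$ fall under one of the three cases of Theorem \ref{height}. This contradicts Proposition \ref{count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A point of the first family in Theorem \ref{main} has defect
\begin{align*}
\frac{a(a+1)}2+\frac{(g-a)(g-a+1)}2>\frac{g(g+1)}4,
\end{align*}
and a point of the second has defect
\begin{align*}
2+\frac{(g-1)(g-2)}2=\frac{g(g+1)}4+\frac{(g-3)(g-4)}4\geq\frac{g(g+1)}4.
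\end{align*}
This proves (1). The commutants of these groups are $\CC^2$ and $\CC^3$, with trivial Rosati involution, which proves (2). If the abelian variety is simple, the blocks are permuted transitively by $\Gal(\Qb/\QQ)$ and so have equal size. This forces $g$ to be even or equal to $3$, which proves (3).
\end{proof}

\section{A brief note on the remaining points}\label{note}

For the curves of Theorem \ref{main}, the Zilber-Pink conjecture is now equivalent to the finiteness of the points in the two listed families. These correspond to products of two generic abelian varieties, to products of a generic abelian variety with two generic elliptic curves, and to the forms of such products with real multiplication.

Our argument does not reach them. Two general conjugates of $\Sp_{2a}\times\Sp_{2g-2a}$ meet in a copy of $\SL_2^a\times\Sp_{2g-4a}$, and two general conjugates of $\SL_2^2\times\Sp_{2g-4}$ also meet in a group of positive dimension. In both cases, the image of the intersection in $G$ contains a conjugate of the Hodge cocharacter. There is then room in $\Theta(H_0,H_v)$ for the Frobenius element of an ordinary reduction, and Lemma \ref{obs} yields no contradiction.

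\end{document}
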